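\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\gO}{\Omega}
\newcommand{\gp}{\varphi}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tf}{\textsc{f}}

\begin{document}

\title[Critical amplitudes of disordered pinning models]{Critical amplitudes of disordered pinning models and the exact range of disorder irrelevance}
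\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free energy of a homogeneous pinning model vanishes at criticality like $h^{1/\ga}$ times an amplitude, which on the hierarchical lattice is the log-periodic Harris function. Disorder is called irrelevant either when it preserves this behavior or when it does not move the critical point. We prove that the two notions coincide at every disorder strength $\gb$, both for the hierarchical and for the renewal model. The critical point is unshifted if and only if the critical exponent is unchanged there, and this happens if and only if the partition function is bounded in $L^{1/(1-\ga)}$. Below the threshold $\gb_c$ at which the shift appears, the amplitude is unchanged too. For $\ga$ slightly smaller than $1/2$ we also describe the threshold itself: we compute $\gb_c$ and the exponent with which the shift sets in, and we show that the amplitude jumps. In the hierarchical case the renormalization flow at $\gb_c$ converges to a universal disordered fixed point, which carries a new oscillatory amplitude.
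\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Pinning models, disorder, and the main issue}
Critical amplitudes of hierarchical models oscillate \cite{DIL}. For the pinning model, Costin and Giacomin \cite{CG} identified the amplitude with a function that T.~E.~Harris had met in branching processes \cite{HaT}. This model was introduced \cite{DHV} to understand what quenched disorder does to a critical behavior. Here we determine how much disorder the behavior found in \cite{CG} withstands. The arguments also apply to the non-hierarchical model, so we treat the two together.

Let $\go_1,\go_2,\ldots$ be IID, centered, of unit variance and with all exponential moments. For $\gb\ge0$ set
\[
\xi_i=\xi_i(\gb):=\frac{e^{\gb\go_i}}{\bbE e^{\gb\go_i}},\qquad \xi_S:=\prod_{i\in S}\xi_i,\qquad v(\gb):=\bbE|\xi_1(\gb)-1|^2 .
\]
Both models have a parameter $\ga\in(0,1)$, and we write $\gamma:=1/\ga$.

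\smallskip\noindent
{\bf (H)} {\sl The hierarchical model.} Let $w:=2^\ga$, $p:=w/2$ and
\begin{equation}\label{eq:H}
R^{(i)}_0=e^h\xi_i,\qquad R^{(i)}_{n+1}=1-p+p\,R_n^{(2i-1)}R_n^{(2i)} .
\end{equation}
We write $R_n=R_n(h)$ for $R_n^{(1)}$. The free energy is $\tf(\gb,h):=\lim_n2^{-n}\bbE\log R_n$. Up to a rescaling this is the model of \cite{DHV,GLT1}, with $p=(B-1)/B$.

\smallskip\noindent
{\bf (R)} {\sl The renewal model.} Let $\tau=\{0=\tau_0<\tau_1<\ldots\}$ be a recurrent renewal process with $K(n):=\bP(\tau_1=n)>0$ for $n\ge 1$ and $K(n)\sim c_Kn^{-1-\ga}$. The free energy is $\tf(\gb,h):=\lim_nn^{-1}\bbE\log Z_n$, where $Z_n:=\bE\prod_{i\in\tau\cap[1,n]}e^h\xi_i$. It does not change if one imposes $n\in\tau$ \cite{G}. We set $\overline K(n):=\bP(\tau_1>n)$ and recall from \cite{Do} that $u(n):=\bP(n\in\tau)\asymp(1+n)^{\ga-1}$.

\smallskip
In both cases $\tf(\gb,\cdot)$ is convex and non-decreasing, and $0\le\tf(\gb,h)\le\tf(0,h)$. The critical point $h_c(\gb):=\sup\{h:\tf(\gb,h)=0\}$ satisfies $h_c(\gb)\ge h_c(0)=0$. In (R), for $h>0$, one has $\bE e^{h-\tf(0,h)\tau_1}=1$, and $\tf(0,h)/h^\gamma$ has a positive limit as $h\searrow0$ \cite{G}. In (H), let $W_n$ be the Galton--Watson process with generating function $1-p+px^2$, let $W:=\lim_nW_n/w^n$ and let $\psi(x):=\bE e^{xW}$. It is shown in \cite{CG} that
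\begin{equation}\label{eq:CG}
\tf(0,h)\stackrel{h\searrow0}\sim h^\gamma\,\gO(\log h),\qquad\text{where}\quad \gO(\log x)=x^{-\gamma}\,\tf(0,\log\psi(x)),
\end{equation}
and that the {\sl Harris function} $\gO$ is $\log w$-periodic and not constant.

The criterion of A.~B.~Harris \cite{HaA} predicts that weak disorder is irrelevant for $\ga<1/2$ and relevant for $\ga>1/2$. As far as weak disorder goes this is well understood. For $\ga\ge1/2$ the critical point is shifted \cite{GLT1,DGLT,AZ,GLT2,GLT3,BL}. For $\ga<1/2$ and $\gb$ small, neither the critical point nor the critical behavior changes \cite{Al,To,GT,La,GLT1}. The proofs of irrelevance rest on second moments, which blow up beyond the value $\gb_2$ defined by
\begin{equation}\label{eq:v2}
v(\gb_2)=v_2,\qquad v_2:=p^{-2}-2\ \ \text{in (H)},\qquad v_2:=\Big(\sum_{n\ge1}u(n)^2\Big)^{-1}\ \ \text{in (R)}
\end{equation}
(we set $\gb_2=\infty$ if there is no solution). For $\gb<\gb_2$ it is known that $\tf(\gb,h)\sim\tf(0,h)$ in (H) \cite{GLT1} and that $\tf(\gb,h)=h^{\gamma+o(1)}$ in (R) \cite{La}. The true threshold, however, is
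\[
\gb_c:=\sup\{\gb:\ h_c(\gb)=0\}\ \ge\ \gb_2 .
\]
For (R) it has a variational characterization \cite{CdH}. As pointed out there, an unshifted critical point is a priori a different matter from an unchanged critical behavior. The main issue is therefore the critical behavior on the whole of $[0,\gb_c]$. Two related questions are listed as open problems in \cite{GLT1}: is $\gb_c>\gb_2$, and does $R_n$ have a non-trivial limit law at the critical point?

\subsection{The Harris function in presence of disorder}
From now on $N\in\{2,4,8,\ldots\}$. We define a {\sl block partition function} by
\begin{equation}\label{eq:Y}
Y_N(h):=\sum_{S\subset\{1,\ldots,N\}}\nu_N(S)\,e^{h|S|}\,\xi_S,\qquad Y_N:=Y_N(0).
\end{equation}
In (H), $\nu_{2^n}$ is the law of the $n$-th generation of the Galton--Watson tree, seen as a set of leaves of the binary tree. Thus $|S|=W_n$ and $Y_{2^n}(h)=R_n(h)$. In (R), $\nu_N(\emptyset):=0$ and $\nu_N(S):=N^{-1-\ga}K(S)$ otherwise, where $K(S)$ is the product of $K(\cdot)$ over the gaps between consecutive points of $S$. The key role is played by the H\"older conjugate of the critical exponent $\gamma$,
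\[
\theta:=\frac1{1-\ga}.
\]

\begin{theorem}\label{th:main}
Consider (H) or (R), with any $\ga\in(0,1)$ and any law of the disorder.
\begin{enumerate}
\item For every $\gb\in[0,\infty)$ the following are equivalent:
\[
\text{\rm(a)}\ h_c(\gb)=0;\qquad
\text{\rm(b)}\ \sup_N\bbE\big[Y_N^{\theta}\big]<\infty;\qquad
\text{\rm(c)}\ \tf(\gb,h)\asymp h^\gamma\ \text{ as }h\searrow0 .
\]
They hold if and only if $\gb\le\gb_c$.
\item For every $\gb<\gb_c$ we have $\tf(\gb,h)\sim\tf(0,h)$ as $h\searrow0$. In particular in (H)
\[
\tf(\gb,h)\stackrel{h\searrow0}\sim h^\gamma\,\gO(\log h),
\]
and moreover $R_n(xw^{-n})\to\psi(x)$ in $L^1$ for every real $x$.
\end{enumerate}
\end{theorem}

So there is no intermediate phase in which the critical point is that of the homogeneous model while the exponent is not. In (H) the proof gives (b) an explicit form: $h_c(\gb)=0$ if and only if $\bbE[R_n(0)^\theta]\le2$ for every $n\ge1$. Since $\theta\ge2$ exactly when $\ga\ge1/2$, condition (b) extends the Harris criterion to disorder of any strength, and it contains the known relevance of disorder in the marginal case $\ga=1/2$.

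\subsection{The threshold, a disordered fixed point and new oscillations}
Part (2) of Theorem~\ref{th:main} cannot be extended to $\gb=\gb_c$. We call the model {\sl nearly marginal} if $\ga<1/2$, $\gb_2<\infty$ and the following holds.
\begin{itemize}
\item In (H): $\ga\ge0.47$ and $2p^3\,\bbE[\xi_1(\gb_2)^3]<1$.
\item In (R): $C_0^{-1}\le n^{1-\ga}u(n)\le C_0$ for some $C_0$ and all $n\ge1$, and $\ga>\ga_0$. Here $\ga_0<1/2$ depends only on $C_0$ and on the law of $\go_1$; it is fixed in \S~\ref{sec:third}.
\end{itemize}
For Gaussian disorder (H) is nearly marginal for all $\ga\in[0.47,1/2)$. For any given disorder law and $\ga$ close enough to $1/2$, so are (H) and the model (R) with $\bE z^{\tau_1}=1-(1-z)^\ga$, which for $\ga=1/2$ is the model built on the simple random walk. We check this in \S~\ref{sec:ex}. For $\ga<1/2$ set
\[
\mu:=\log_2(2-2p^2)\ \ \text{in (H)},\qquad \mu:=1-2\ga\ \ \text{in (R)},
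\]
so that $\mu\in(0,1)$.

\begin{theorem}\label{th:threshold}
If (H) or (R) is nearly marginal, then $\gb_c=\gb_2$ and
\begin{equation}\label{eq:shift}
h_c(\gb)\asymp(\gb-\gb_c)^{\ga/\mu}\qquad\text{as }\gb\searrow\gb_c .
\end{equation}
Moreover the amplitude jumps at $\gb_c$:
\begin{equation}\label{eq:jump}
0<\liminf_{h\searrow0}\frac{\tf(\gb_c,h)}{\tf(0,h)}\le\limsup_{h\searrow0}\frac{\tf(\gb_c,h)}{\tf(0,h)}<1 .
\end{equation}
\end{theorem}

In the hierarchical case we can say what takes the place of the Harris function.

\begin{theorem}\label{th:fixed}
Let (H) be nearly marginal and let $\gb=\gb_c$.
\begin{enumerate}
\item The law of $R_n(0)$ converges to a fixed point of the recursion \eqref{eq:H}, with mean $1$ and variance $p^{-2}-2>0$.
\item There is a continuous $\log w$-periodic function $\gO_*$, with $0<\gO_*<\gO$, such that
\[
\tf(\gb_c,h)\stackrel{h\searrow0}\sim h^\gamma\,\gO_*(\log h).
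\]
\end{enumerate}
The fixed point and $\gO_*$ depend on $\ga$ but not on the law of the disorder. If $\ga$ is close enough to $1/2$, then $\gO_*$ is not constant.
\end{theorem}

An unstable fixed point separating weak from strong disorder was predicted, by field-theoretic renormalization, in \cite{MB}.

\begin{rem}\label{rem:strict}\rm
Some condition on the disorder is needed in these two theorems. For every model (H) or (R) with $\ga<1/2$ there is a two-valued disorder for which $\gb_c>\gb_2$, see \S~\ref{sec:ex}. Hence the answer to the first question of \cite{GLT1} quoted above is not determined by $\ga$. Outside the nearly marginal case we obtain the exponent at $\gb_c$, but not the amplitude.
\end{rem}

The proofs combine two mechanisms. The first is that blocks with tails heavier than $t^{-\theta}$ force a shift of the critical point. The idea of detecting the size-biased environment through a rare event is taken from the work of Junk and Lacoin on directed polymers \cite{JL1,JL2}, where $1+2/d$ plays the role of $\theta$. It is fed into the fractional moment and coarse graining method of \cite{GLT1,DGLT,GLT2}. The second mechanism is an interpolation in {\sl complex} $\gb$, which carries information out of the $L^2$ region. It turns boundedness at one value of $\gb$ into self-averaging at all smaller values, and read backwards it yields \eqref{eq:shift}.

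\section{Proofs}

The letters $c,C$ denote positive constants that may change from line to line. In \S~\ref{sec:blocks} and \S~\ref{sec:rare} they depend neither on $N$ nor on the disorder. We write $\|\cdot\|_s$ for the norm of $L^s(\bbP)$. The $i$-th {\sl cell} is the set of integers in $((i-1)N,iN]$, and $Y^{(i)}_N$ is the translate of $Y_N$ to this cell. If $g$ is a function of $S$, then $Y_N^g$ is \eqref{eq:Y} with $g(S)$ in place of $e^{h|S|}$.

\subsection{Block partition functions}\label{sec:blocks}

\begin{lemma}\label{th:block}
In both models:
\begin{enumerate}
\item $c\le\bbE Y_N\le C$ and $\nu_N(|S|\ge cN^\ga)\ge c$;
\item $Y_{2N}\ge c\,Y_N^{(1)}Y_N^{(2)}$, with $c=p$ in (H);
\item $N\tf(\gb,h)\ge\bbE\log^+Y_N(h)-C$;
\item if $h\in[0,1]$ and $A:=N\tf(0,h)$, then $c(1+A)^{-2}e^A\le\bbE Y_N(h)\le Ce^A$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (H), (1) holds because $W_n/w^n$ has mean one and bounded variance, and (2) is clear. For $n\ge1$ we have $R_n\ge1-p$, so $R_{n+1}/(R_n^{(1)}R_n^{(2)})\in[p,C]$. Therefore
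\begin{equation}\label{eq:fv}
|2^n\tf(\gb,h)-\bbE\log R_n|\le C .
\end{equation}
This gives (3) and, when applied with $\gb=0$, also (4).

In (R), $\bbE Y_N=N^{-1-\ga}\sum_{1\le a\le b\le N}u(b-a)\asymp1$, and the sets of any given cardinality have total mass at most $N^{-\ga}$. This gives (1), while (2) follows from $\min_{j\le2N}K(j)\ge cN^{-1-\ga}$. For (3), restrict $Z_{kN}$ to the trajectories that visit exactly those cells $i\le k$ for which $Y_N^{(i)}(h)\ge1$. A jump from cell $i\ge 0$ to cell $i'>i$ has weight at least $N^{-1-\ga}e^{-C(i'-i)}$, so
\[
\log Z_{kN}\ge\sum_{i\le k}\log^+Y_N^{(i)}(h)-Ck+\log\overline K(kN).
\]
This proves (3), and the case $\gb=0$ is the upper bound in (4).

For the lower bound let $\tf_0:=\tf(0,h)\le1$ and $z_j:=\bE[e^{h|\tau\cap[0,j]|};j\in\tau]$. Stopping the martingale $e^{hk-\tf_0\tau_k}$ at the first renewal after $n$ gives
\[
e^{\tf_0n}\le\bE e^{h|\tau\cap[0,n]|}=\sum_{j\le n}z_j\overline K(n-j).
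\]
Summing over the pairs $0\le n\le k<N$ we get
\[
\sum_{n<N}(N-n)e^{\tf_0n}\le CN^{1-\ga}\sum_{j<N}(N-j)z_j=CN^2\,\bbE Y_N(h).
\]
The terms with $N-n\le1/\tf_0$ show that the left-hand side is at least $ce^AN^2(1+A)^{-2}$.
\end{proof}

\begin{lemma}\label{th:lower}
For $s>1$ and $M<\infty$ there is $C_{s,M}$ such that, if $\|Y_N\|_s\le M$, then $\tf(\gb,h)\ge1/N$ for $h\ge C_{s,M}N^{-\ga}$.
\end{lemma}

\begin{proof}
Let $g$ be the indicator of $|S|\ge cN^\ga$. Then $Y_N^g\le Y_N$ and $\bbE Y^g_N\ge c$, so H\"older's inequality gives $\bbP(Y_N^g\ge c/2)\ge(c/2M)^{s/(s-1)}$. Since $Y_N(h)\ge e^{chN^\ga}Y_N^g$, we conclude by Lemma~\ref{th:block}(3).
\end{proof}

Set $\zeta_i:=\xi_i-1$ and $\zeta_I:=\prod_{i\in I}\zeta_i$. Then
\begin{equation}\label{eq:chaos}
X_N:=Y_N-\bbE Y_N=\sum_{I\ne\emptyset}\nu_N(S\supset I)\,\zeta_I .
\end{equation}
The variance of $Y_N$ is thus $V_N(v(\gb))$, where $V_N(v):=\sum_{I\ne\emptyset}\nu_N(S\supset I)^2v^{|I|}$. The next two lemmas are computations, which we postpone to Section~\ref{sec:quant}.

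\begin{lemma}\label{th:var}
If $\ga\ge1/2$, then $V_N(v)\to\infty$ for every $v>0$. If $\ga<1/2$, then
\begin{enumerate}
\item $\inf_NV_N(v_2)>0$;
\item $\sup_NV_N(v_2+AN^{-\mu})<\infty$ for every $A\ge0$;
\item $\lim_{A\to\infty}\limsup_NV_N(v_2-AN^{-\mu})=0$. In particular $V_N(v)\to0$ for $v<v_2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{th:third}
If the model is nearly marginal and $\gb=\gb_2$, then $\sup_N\bbE Y_N^3<\infty$.
\end{lemma}

\subsection{Rare blocks and the critical point}\label{sec:rare}

\begin{proposition}\label{th:rare}
For every $a\in(0,\ga)$ there are $\rho_0,c_a>0$, depending only on $a$ and on the homogeneous model, with the following property. Let $G$ be an event determined by $\go_1,\ldots,\go_N$ such that
\[
0<\rho:=\bbP(G)\le\rho_0\qquad\text{and}\qquad\bbE[Y_N;G]\ge\rho^a .
\]
Then $h_c(\gb)\ge c_a(\rho/N)^\ga$.
\end{proposition}

\begin{proof}
We first choose a small $\eta>0$, and then $\rho_0$ and $\eta_1$ small in terms of $\eta$. Let $m=2^k$ satisfy $\eta/4<m\rho\le\eta/2$, and set $\ell:=mN$ and $h:=\eta_1\ell^{-\ga}$. It suffices to show that $\tf(\gb,h)=0$.

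\smallskip\noindent
{\sl The model (H).} Let $N=2^n$ and let $\cA$ be the event that the translate of $G$ occurs in one of the first $m$ cells. Then $\bbP(\cA)\le\eta$. We have $R_{n+k}(0)=\sum_J\nu_m(J)\prod_{i\in J}Y_N^{(i)}$, and the term $\nu_m(\emptyset)$ is at most the extinction probability $q=(1-p)/p$. Hence
\[
\bbE\big[(R_{n+k}(0)-q)_+;\cA^c\big]\le\bE\big[(1-\rho^a)^{W_k};W_k>0\big].
\]
As $\rho\to0$ we have $\rho^aw^k=\rho^am^\ga\to\infty$. Since $W>0$ almost surely on survival, the right-hand side is at most $\eta$ for $\rho_0$ small. By Jensen's inequality $\bbE[R_{n+k}(h)-R_{n+k}(0)]\le\psi(\eta_1)-1\le\eta$.

Set $\Delta_j:=(R_j(h)-q)_+$ and fix $\kappa\in(0,1)$ with $2(1-p)^\kappa<1$. H\"older's inequality, applied on $\cA^c$ and on $\cA$, gives $\bbE\Delta_{n+k}^\kappa\le(2\eta)^\kappa+2\eta^{1-\kappa}$. On the other hand \eqref{eq:H} gives $\Delta_{j+1}\le(1-p)(\Delta_j+\Delta_j')+\Delta_j\Delta_j'$, with $\Delta_j'$ an independent copy of $\Delta_j$. So
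\[
\bbE\Delta_{j+1}^\kappa\le2(1-p)^\kappa\,\bbE\Delta_j^\kappa+(\bbE\Delta_j^\kappa)^2 .
\]
For $\eta$ small it follows that $\bbE\Delta_j^\kappa\to0$, whence $\tf(\gb,h)=0$.

\smallskip\noindent
{\sl The model (R): detecting the rare event.} Now let $\cA$ be the event that $G$ occurs in one of the first $2m$ cells. Again $\bbP(\cA)\le\eta$. For $1\le x\le\ell$ let $\bP_x$ be the law of the renewal started at $x$, and let $Z^x(h):=\bE_x\prod_{i\in\tau\cap[x,2\ell]}e^h\xi_i$. We claim that
\begin{equation}\label{eq:detect}
\bbE[Z^x(0);\cA^c]\le\eta .
\end{equation}
The left-hand side is the probability of $\cA^c$ when we first sample $\tau$ under $\bP_x$, and then sample independent $\go_i$, with law tilted by $\xi_i$ if $i\in\tau$ and untilted otherwise.

We cut $\tau$ into {\sl trials}, the first of which starts at $x$. A trial that starts at a renewal $y$ in cell $i$ has cell $i+2$ as its target. It ends at the first renewal beyond the target, where the next trial starts. It succeeds if $G$ occurs in the target.

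Let $\emptyset\neq S\subset\{1,\ldots,N\}$. The renewal has trace $S$ on the target (up to translation) if it reaches a point of $[y,y+N]$, jumps from there to the first point of $S$, runs through $S$, and then makes a jump of length in $(N,2N]$. This has probability at least
\begin{equation}\label{eq:trial}
\Big(\sum_{j\le N}u(j)\Big)\cdot cN^{-1-\ga}\cdot K(S)\cdot cN^{-\ga}\ \ge\ c\,\nu_N(S).
\end{equation}
Given the past, each trial therefore succeeds with probability at least $c\,\bbE[Y_N;G]\ge c\rho^a$. By Wald's identity the length $L$ of a trial satisfies
\[
\bE[L\wedge\ell]\le\bE|\tau\cap[0,3N]|\ \bE[\tau_1\wedge\ell]\le CN^\ga\ell^{1-\ga}=C\ell m^{-\ga}.
\]
If the first $r$ trials have total length less than $\ell$, their targets are among the first $2m$ cells. So the left-hand side of \eqref{eq:detect} is at most $Crm^{-\ga}+\exp(-cr\rho^a)$. With $r=\lceil\rho^{-(a+\ga)/2}\rceil$ this vanishes as $\rho\to0$, and the claim is proved.

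\smallskip\noindent
{\sl The model (R): coarse graining.} Fix $\kappa\in(1/(1+\ga),1)$. Set $\chi:=\eta^{(1-\kappa)/\kappa}$ on $\cA$ and $\chi:=1$ on $\cA^c$, so that $\bbE\chi^{-\kappa/(1-\kappa)}\le2$. The variable $|\tau\cap[0,2\ell]|$ is dominated by a geometric variable of mean $1/\overline K(2\ell)\le C\ell^\ga$. Hence $\bbE Z^x(h)\le1+\eta$ for $\eta_1$ small, and \eqref{eq:detect} gives
\begin{equation}\label{eq:oneblock}
\bbE[\chi Z^x(h)]\le\eta':=2\eta+\eta^{(1-\kappa)/\kappa}\qquad(1\le x\le\ell).
\end{equation}

Let $Z:=\bE_1\prod_{i\in\tau\cap[1,n]}e^h\xi_i$, which has the same free energy as $Z_n$. Set $T_0:=1$ and $i_0:=0$. Let $T_{j+1}$ be the first renewal beyond $(i_j+2)\ell$, and define $i_{j+1}$ by $T_{j+1}\in(i_{j+1}\ell,(i_{j+1}+1)\ell]$. Let $r$ be the last index with $T_r\le n$. The windows $(i_j\ell,(i_j+2)\ell]$, $j\le r$, are disjoint and cover $\tau\cap[1,n]$. We split $Z=\sum_{\mathbf i}Z^{\mathbf i}$ according to $\mathbf i=(i_0,\ldots,i_r)$ and call $\chi_j$ the translate of $\chi$ to the $j$-th window.

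Given $\tau\cap[1,2\ell]$, the probability that the next renewal falls in $(d\ell,(d+1)\ell]$ is at most $Cd^{-1-\ga}$. Indeed this is trivial for $d=2$, and for $d\ge3$ the probability is at most $C\ell(d\ell)^{-1-\ga}/\overline K(2\ell)$. We now use H\"older's inequality, then the Markov property at the times $T_j$ together with \eqref{eq:oneblock}. The last window contributes at most $1+\eta\le2$, and we get
\[
\bbE\big[(Z^{\mathbf i})^\kappa\big]\le2^r\,\bbE\Big[Z^{\mathbf i}\prod_{j<r}\chi_j\Big]^\kappa\le2\prod_{j<r}\frac{2(C\eta')^\kappa}{(i_{j+1}-i_j)^{\kappa(1+\ga)}} .
\]
Choose $\eta$ so that $2(C\eta')^\kappa\sum_{d\ge2}d^{-\kappa(1+\ga)}\le1/2$. Then $\bbE Z^\kappa\le\sum_{\mathbf i}\bbE[(Z^{\mathbf i})^\kappa]\le4$ for every $n$, and $\tf(\gb,h)=0$.
\end{proof}

\begin{cor}\label{th:crit}
For $s\in(1,\theta)$ there are constants $M_s,c_s,C_s$, independent of $N$ and $\gb$, such that $\|Y_N\|_s>M_s$ implies $h_c(\gb)>0$. If $\ga<1/2$, it implies more precisely
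\[
h_c(\gb)\ge c_s\,N^{-\ga}\,\|Y_N\|_2^{-C_s}.
\]
\end{cor}

\begin{proof}
Take $s'\in(s,\theta)$ and $a:=1-1/s'<\ga$. By Markov's inequality there is $t_0$ such that $\bbP(Y_N\ge t_0)\le\rho_0$ for all $N$ and $\gb$. If $\bbP(Y_N\ge t)\le t^{-s'}$ for all $t\ge t_0$, then $\|Y_N\|_s$ is at most a constant $M_s$. Otherwise, for some $t\ge t_0$, the event $G=\{Y_N\ge t\}$ has probability $\rho>t^{-s'}$. Then $\bbE[Y_N;G]\ge t\rho\ge\rho^a$ and Proposition~\ref{th:rare} applies. If $\ga<1/2$, then $s'<2$, and $\bbE Y_N^2\ge t^2\rho\ge\rho^{1-2/s'}$ bounds $\rho$ from below.
\end{proof}

\subsection{Complex values of $\gb$}
For $z$ in a complex neighborhood of the real axis, $\xi_i(z)$ is holomorphic with values in $L^2$ and has mean one. The function $v(z):=\bbE|\zeta_1(z)|^2$ is smooth. The next lemma is in the spirit of Stein's theorem on the analyticity of symmetric Markov semigroups \cite{St}. As for hypercontractivity, the proof tensorizes an inequality in one variable.

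\begin{lemma}\label{th:interp}
Fix $s\in(1,2)$ and $0<b_0<b_1$. For every sufficiently small $\gep>0$ there is $\vartheta\in(0,1)$ with the following property. Let $X(z)=\sum_Ic_I\zeta_I(z)$ be any finite sum with constant coefficients. If $b_0\le\gb_0<\gb'\le b_1$ and $\gb_0\le\gb\le\gb'-\gep(\gb'-\gb_0)$, then
\begin{equation}\label{eq:interp}
\|X(\gb)\|_s\ \le\ \|X(\gb')\|_s^{1-\vartheta}\ \sup_{|z-\gb_0|\le\gep(\gb'-\gb_0)}\|X(z)\|_s^{\vartheta}.
\end{equation}
\end{lemma}

\begin{proof}
For a $C^1$ function $\gp$ whose derivative grows at most polynomially, and real $t$, we have
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\bbE\gp(\xi_1(t))=\frac12\bbE\Big[\xi_1\xi_2\big(\gp'(\xi_1)-\gp'(\xi_2)\big)(\go_1-\go_2)\Big].
\end{equation}
Let $a,b\in\mathbb C$ with $|a|+|b|=1$, and set $\Phi(z):=\bbE|a+b\zeta_1(z)|^s$. The function $\gp(x)=|a+b(x-1)|^s$ has an absolutely continuous derivative, and for almost every $x\ge0$
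\[
\gp''(x)\ge s(s-1)|b|^2|a+b(x-1)|^{s-2}\ge s(s-1)|b|^2(1+x)^{s-2}.
\]
By \eqref{eq:deriv}, $\Phi'(t)\ge|b|^2\frac d{dt}\bbE(1+\xi_1(t))^s$, and the last derivative is continuous and positive for $t>0$. So $\Phi'(t)\ge c|b|^2$ on $[b_0,b_1]$.

The gradient of $y\mapsto|y|^s$ on $\mathbb C$ is $H(y)=s|y|^{s-2}y$. We have
\[
|H(a+b\zeta_1)-H(a)|\le C|b|(1+|\zeta_1|).
\]
If $|b|\ge1/2$ this holds because $H$ grows sublinearly. If $|a|\ge1/2$ one uses in addition that $H$ is Lipschitz near $a$. Since $\bbE\zeta_1'(z)=0$, we may subtract $H(a)$ from $H(a+b\zeta_1)$ when differentiating $\Phi$. Hence, in a complex neighborhood of $[b_0,b_1]$,
\[
|\nabla\Phi(z)|\le C|b|^2\,\bbE\big[(1+|\zeta_1(z)|)\,|\zeta_1'(z)|\big]\le C|b|^2 .
\]

These two bounds show that there is $c_1>0$, independent of $a,b,\gb_0,\gb'$, such that $\Phi(z)\le\Phi(\gb')$ on
\[
U:=\bigcup_{\gb_0\le t<\gb'}\{z:\ |z-t|<c_1(\gb'-t)\}.
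\]
By homogeneity this holds for all $a,b\in\mathbb C$. Now $X$ is affine in each of the independent variables $\zeta_i$. Replacing $\zeta_i(z)$ by $\zeta_i(\gb')$, one index at a time, we obtain $\|X(z)\|_s\le\|X(\gb')\|_s$ for $z\in U$.

Finally map $[\gb_0,\gb']$ affinely onto $[0,1]$. Then $U$ becomes a fixed domain, which for $\gep<c_1$ contains the closed disc of radius $\gep$ around $0$ and the segment $[0,1-\gep]$. The two-constants theorem, applied to the holomorphic functions $z\mapsto\bbE[X(z)Q]$ with $\|Q\|_{s/(s-1)}=1$, gives \eqref{eq:interp}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Assume (a) and let $s\in(1,\theta)$. By Corollary~\ref{th:crit}, $\|Y_N\|_s$ is bounded. With $c$ the constant of Lemma~\ref{th:block}(2) we have $c\|Y_{2N}\|_s\ge(c\|Y_N\|_s)^2$, so boundedness forces $c\|Y_N\|_s\le1$. Letting $s\nearrow\theta$ we get
\begin{equation}\label{eq:closed}
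\|Y_N\|_\theta\le1/c\qquad\text{for every }N,
\end{equation}
which implies (b). In (H) we have $c^{-\theta}=p^{-\theta}=2$. Next, (b) implies (c), by Lemma~\ref{th:lower} with $N\asymp h^{-\gamma}$ and by $\tf(\gb,h)\le\tf(0,h)$. Clearly (c) implies (a).

The three conditions are therefore equivalent to \eqref{eq:closed}. Now $\bbE Y_N^\theta$ is continuous in $\gb$. It is also non-decreasing, by \eqref{eq:deriv}, because $Y_N^\theta$ is convex in each $\xi_i$. So \eqref{eq:closed} holds exactly for $\gb\le\gb_c$, and (1) is proved.

If $\ga\ge1/2$, then (b) and Lemma~\ref{th:var} give $\gb_c=0$. For (2) we may thus assume $\ga<1/2$ and $0<\gb<\gb_c$. Fix $s\in(1,\theta)$, $\gb'\in(\gb,\gb_c)$ and $0<\gb_0<\gb\wedge\gb_2$. We apply Lemma~\ref{th:interp} to $X=Y_N^g-\bbE Y_N^g$, where $0\le g\le1$. By (b), $\|X(\gb')\|_s\le C$. For $\gep$ small we have $v(z)\le v'$ on the disc in \eqref{eq:interp}, for some $v'<v_2$. The coefficients of $X$ are dominated by those in \eqref{eq:chaos}, so on this disc $\|X(z)\|_s^2\le\|X(z)\|_2^2\le V_N(v')$, which tends to zero. We conclude that
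\begin{equation}\label{eq:selfav}
\lim_{N\to\infty}\ \sup_{0\le g\le1}\|Y_N^g-\bbE Y_N^g\|_s=0 .
\end{equation}

Fix $A\ge1$ and, for $h$ small, choose $N$ with $N\tf(0,h)\in[A,2A)$. Let $g:=e^{h|S|}\wedge M$. Since $\tf(0,2h)\le C\tf(0,h)$, Lemma~\ref{th:block}(4) gives
\[
0\le\bbE[Y_N(h)-Y_N^g]\le\bbE Y_N(2h)/M\le Ce^{CA}/M .
\]
So we can choose $M=M(A)$ such that $\bbE Y_N^g\ge\bbE Y_N(h)/2$. As $h\searrow0$ we have $N\to\infty$, and \eqref{eq:selfav} yields $\bbE\log^+Y_N^g\ge\log\bbE Y_N^g-o(1)$. By Lemma~\ref{th:block}(3)--(4), for $h$ small,
\[
N\tf(\gb,h)\ge N\tf(0,h)-2\log(1+2A)-C,
\]
with $C$ independent of $A$. We divide by $N\tf(0,h)\ge A$ and let $h\searrow0$, then $A\to\infty$. This gives $\tf(\gb,h)\sim\tf(0,h)$. In (H) with $h=xw^{-n}$ the truncation error is at most $\psi(2x)/M$, so \eqref{eq:selfav} also gives $R_n(xw^{-n})\to\psi(x)$ in $L^1$. \qed

\subsection{Proof of Theorem~\ref{th:threshold}}
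Since $\theta<2$, Lemma~\ref{th:var}(2) and Theorem~\ref{th:main} give $\gb_c\ge\gb_2$. Lemmas~\ref{th:var}(1) and \ref{th:third}, together with $(\bbE X_N^2)^2\le\bbE|X_N|\,\bbE|X_N|^3$, show that there is no self-averaging at $\gb_2$:
\begin{equation}\label{eq:nosa}
\inf_N\|X_N(\gb_2)\|_1>0 .
\end{equation}

Let $\gb'=\gb_2+\gd$ with $\gd>0$ small. Given $A\ge1$, choose $N$ with $N^\mu\gd\in[A,2A)$. Since $v(\gb')\le v_2+C\gd$, Lemma~\ref{th:var}(2) gives
\begin{equation}\label{eq:L2A}
\|Y_N\|_2\le C(A)\qquad\text{at }\gb'.
\end{equation}
With $A=1$, Lemma~\ref{th:lower} then gives $h_c(\gb')\le CN^{-\ga}\le C\gd^{\ga/\mu}$.

For the opposite bound fix $s\in(1,\theta)$, and apply Lemma~\ref{th:interp} to $X_N$ with $\gb_0=\gb_2-\gd$ and $\gb=\gb_2$. By \eqref{eq:deriv} we have $v'(\gb_2)>0$. So for $\gep$ small, independently of $\gd$, we have $v(z)\le v_2-c\gd$ whenever $|z-\gb_0|\le2\gep\gd$. In view of \eqref{eq:nosa} we obtain
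\[
c\ \le\ \|X_N(\gb')\|_s^{1-\vartheta}\ V_N(v_2-cAN^{-\mu})^{\vartheta/2},
\]
where $c$ and $\vartheta$ depend neither on $A$ nor on $\gd$. By Lemma~\ref{th:var}(3) we can fix $A$ so large that $\|Y_N\|_s>M_s$ at $\gb'$, for all small $\gd$. Corollary~\ref{th:crit} and \eqref{eq:L2A} give $h_c(\gb')\ge cN^{-\ga}\ge c\gd^{\ga/\mu}$. Hence $\gb_c=\gb_2$ and \eqref{eq:shift} holds.

The first inequality in \eqref{eq:jump} is condition (c) of Theorem~\ref{th:main}. For the last one we use Morita's constrained annealing \cite{Mo} at the scale of the correlation length. Let $\gb=\gb_2$ and $\tf_0:=\tf(0,h)$, and choose $N$ with $N\tf_0\in[1,2)$. Let $\phi:=\ind_{X_N>0}-\bbP(X_N>0)$, and let $\phi_i$ be its translate to cell $i$. Set $D(S):=\bbE[\xi_S\phi]$. By the FKG inequality and \eqref{eq:nosa},
\begin{equation}\label{eq:D}
0\le D(S)\le1,\qquad\sum_S\nu_N(S)D(S)=\tfrac12\|X_N\|_1\ge c .
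\end{equation}
For $\gep\in(0,1)$ we have $\bbE[\xi_Se^{-\gep\phi}]\le1-\gep D(S)+\gep^2$. Since the $\phi_i$ are centered, any partition function $Z$ on $k$ cells satisfies
\begin{equation}\label{eq:Morita}
\bbE\log Z\le\log\bbE\big[Ze^{-\gep(\phi_1+\ldots+\phi_k)}\big].
\end{equation}

In (H) this gives $N\tf(\gb,h)\le\gep^2+\tf(0,\log a_\gep)$, where
\[
a_\gep:=\frac{\bbE[Y_N(h)e^{-\gep\phi}]}{\bbE e^{-\gep\phi}}\le a_0(1+\gep^2)-c\gep .
\]
Since $\tf(0,\log a_0)=N\tf_0\in[1,2)$, the number $\log a_0$ stays in a compact subset of $(0,\infty)$. Near this set the slope of the convex function $\tf(0,\cdot)$ is bounded below. Therefore, for $\gep$ small,
\begin{equation}\label{eq:drop}
N\tf(\gb,h)\le N\tf_0-c\gep+C\gep^2 .
\end{equation}

In (R) let $\widetilde\bP$ be the law of the renewal with step distribution $\widetilde K(n)=K(n)e^{h-\tf_0n}$, and let $D_i$ be the value of $D$ on the trace of $\tau$ on cell $i$. For the partition function with $kN\in\tau$, the right-hand side of \eqref{eq:Morita} is at most
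\[
kN\tf_0+k\gep^2+\log\widetilde\bE\,e^{-\gep(D_1+\ldots+D_k)}.
\]
We have $\widetilde K(n+jN)\le Ce^{-j}\widetilde K(n)$ for $n,j\ge1$. So, given the past up to $iN$, there is a renewal in cell $i+1$ with probability at least $c$. The trajectories counted in \eqref{eq:trial} have length at most $5N$, so that bound also holds under $\widetilde\bP$, with an extra factor $e^{-10}$. By \eqref{eq:D} the conditional expectation of $D_{i+3}$ is thus at least $c$. Hence $\widetilde\bE e^{-\gep(D_1+\ldots+D_k)}\le(1-c\gep)^{\lfloor k/3\rfloor}$, and \eqref{eq:drop} holds again.

In both cases a small fixed $\gep$ in \eqref{eq:drop} completes the proof, because $N\tf_0<2$. \qed

\subsection{Proof of Theorem~\ref{th:fixed}}
Let $\gb=\gb_2$, fix $x\ge0$ and take $h=xw^{-n}$. Denote by $a_k$ the mean of $R_k(h)$, write its variance as $v_2(1+e_k)$, and set $t_k:=p^3\bbE R_k(h)^3$. Since $p^2(2+v_2)=1$, the recursion \eqref{eq:H} gives $e_0=e^{2h}-1$ and
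\begin{align}
e_{k+1}&=e_k+(1+e_k)\big(p^2v_2\,e_k+2p^2(a_k^2-1)\big),\label{eq:e}\\
t_{k+1}&=t_k^2+p^3(1-p)\Big((1-p)^2+3p(1-p)a_k^2+3p^2\big(a_k^2+v_2(1+e_k)\big)^2\Big).\label{eq:t}
\end{align}
For $k\le n$ we have $1\le a_k\le\psi(xw^{k-n})\le1+Cw^{k-n}$. As $1+p^2v_2=2^\mu$, we get
\[
0\le e_{k+1}\le2^\mu e_k+e_k^2+C(1+e_k)w^{k-n}.
\]
In our range of $\ga$ we have $2^\mu<1.1$ and $w>1.3$. Choose $C'\ge1$ with $C'(w-2^\mu)\ge2C+1$ and $e_0\le C'w^{-n}$, and then $j_0$ with $C'^2w^{-j_0}\le1$. By induction $e_k\le C'w^{k-n}$ for $k\le n-j_0$. The remaining $j_0$ steps only change the constant, so
\begin{equation}\label{eq:ek}
0\le e_k\le Cw^{k-n}\qquad\text{for }k\le n .
\end{equation}
Here $C$ depends on $x$, but it is uniform in $\ga\in[0.47,1/2)$, because the Poincar\'e function $\psi$ depends continuously on $p$.

By \eqref{eq:t} and \eqref{eq:ek}, $t_{k+1}\le t_k^2+c_3(p)+Cw^{k-n}$, with the constant $c_3(p)<1/4$ of \eqref{eq:c3} below. Choose $\bar t\in(p^3\bbE\xi_1^3,1/2)$ with $\bar t^{\,2}+c_3(p)<\bar t$. Then there is $j_1$ such that, for $n$ large, $t_k\le\bar t$ for $k\le n-j_1$, and $t_k\le C$ for $k\le n$.

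Let $T$ be the map induced by \eqref{eq:H} on probability laws. Along a subsequence of any sequence $n\to\infty$, the law of $R_{n-j}(xw^{-n})$ converges, for every $j\ge0$, to a law $\cL_j$. By the bounds above:
\begin{itemize}
\item $\cL_j=T\cL_{j+1}$;
\item $\cL_j$ has mean $\psi(xw^{-j})$ and variance $v_2+O(w^{-j})$;
\item the third moments $m_3(\cL_j)$ satisfy $\limsup_j2p^3m_3(\cL_j)<1$.
\end{itemize}

We claim that there is only one sequence with these properties. Let $(\cL'_j)$ be another one, and let $\gd_j$ be the difference of the variances. A law with mean $a$ and variance $V$ is mapped by $T$ to a law with variance $p^2(2a^2V+V^2)$. So $\gd_j=(2^\mu+o(1))\gd_{j+1}$ as $j\to\infty$. Since $\gd_j=O(w^{-j})$ and $2^\mu<w$, all the $\gd_j$ vanish. Next consider Zolotarev's distance \cite{Zo}
\[
d_j:=\sup\Big\{\Big|\int\gp\,d\cL_j-\int\gp\,d\cL_j'\Big|:\ \|\gp'''\|_\infty\le1\Big\}.
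\]
The first two moments agree, so $d_j\le(m_3(\cL_j)+m_3(\cL_j'))/6$, which is bounded for large $j$. Replacing the two factors in \eqref{eq:H} one at a time gives
\[
d_j\le p^3\big(m_3(\cL_{j+1})+m_3(\cL'_{j+1})\big)\,d_{j+1}.
\]
For large $j$ the prefactor is at most a constant smaller than one. So $d_j=0$ for large $j$, and the claim follows.

Therefore the law of $R_n(xw^{-n})$ converges to a law $\cL^x:=\cL_0$ that does not depend on the law of the disorder. For $x=0$ all the $\cL_j$ coincide, which is part (1).

For a law $\cL$ on $[1-p,\infty)$ with finite mean set $\cF(\cL):=\lim_k2^{-k}\int\log y\,(T^k\cL)(dy)$. As in \eqref{eq:fv}, the error at step $k$ is at most $C2^{-k}$. So $\cF$ is continuous, jointly in $p$ and $\cL$, along weakly convergent sequences with bounded means. Since $2^n\tf(\gb,h)$ is the value of $\cF$ at the law of $R_n(h)$, we get for $x>0$
\begin{equation}\label{eq:Ostar}
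\lim_{n\to\infty}2^n\tf(\gb_c,xw^{-n})=\cF(\cL^x)=:x^\gamma\,\gO_*(\log x).
\end{equation}
The functions on the left are convex in $x$, so the limit is continuous and the convergence is uniform on $[1,w]$. Replacing $(n,x)$ by $(n+1,wx)$ shows that $\gO_*$ is $\log w$-periodic. Since $(xw^{-n})^\gamma=2^{-n}x^\gamma$, the asymptotics in (2) follow, and $0<\gO_*<\gO$ by \eqref{eq:jump}.

Finally let $\ga\nearrow1/2$. Then $v_2\to0$, so the variance of $\cL^x$ vanishes by \eqref{eq:ek}. By \eqref{eq:Ostar}, \eqref{eq:CG} and the continuity of $\cF$, the function $\gO_*$ converges pointwise to the Harris function of the model with $\ga=1/2$. The latter is not constant \cite{CG}, so neither is $\gO_*$ for $\ga$ close to $1/2$. \qed

\section{On quantitative estimates}\label{sec:quant}

\subsection{Estimating the variance}
We prove Lemma~\ref{th:var}. In (H), $V_{2^n}$ is the $n$-th iterate of $\Lambda(v)=p^2(2v+v^2)$. If $\ga\ge1/2$, then $\Lambda(v)\ge v+v^2/2$ and the iterates diverge. If $\ga<1/2$, then $v_2$ is a repelling fixed point with multiplier $2^\mu$. So $V_N(v_2+xN^{-\mu})$ converges, for every $x$, to the Poincar\'e function $\Psi(x)$ of $\Lambda$ at $v_2$ \cite{Mi}. This gives (1) and (2). The function $\Psi$ is non-decreasing, with $\Psi(0)=v_2$, $\Psi'(0)=1$ and $\Psi(2^\mu x)=\Lambda(\Psi(x))$. The iterates of $\Lambda$ tend to zero on $[0,v_2)$, so $\Psi(-\infty)=0$, which is (3).

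In (R) let $u(I)$ be the product of $u(\cdot)$ over the gaps of $I$. Then
\begin{equation}\label{eq:coef}
\nu_N(S\supset I)=N^{-1-\ga}\Big(\sum_{j<\min I}u(j)\Big)u(I)\Big(\sum_{j\le N-\max I}u(j)\Big)\le CN^{\ga-1}u(I),
\end{equation}
and a matching lower bound holds for $I\subset[N/4,3N/4]$. If $\ga\ge1/2$, there is $m$ with $v\sum_{j=1}^mu(j)^2\ge2$. The sets $I$ whose gaps are at most $m$ then make $V_N(v)$ grow exponentially.

Let $\ga<1/2$, and let $\sigma$ be the renewal with step distribution $v_2u(n)^2\asymp n^{-1-\mu}$. With $G_n(v):=\sum_{k\ge0}(v/v_2)^k\,\bP(\sigma_k\le n)$, \eqref{eq:coef} gives
\[
cvN^{-\mu}G_{N/4}(v)\le V_N(v)\le CvN^{-\mu}G_N(v).
\]
From $\bP(\sigma_k>n)\le k\bE[\sigma_1\wedge n]/n\le Ckn^{-\mu}$ we get $G_n(v_2)\ge cn^\mu$, hence (1). For $1\le t\le N$ we have
\[
\bP(\sigma_k\le N)\le e^t\big(\bE e^{-t\sigma_1/N}\big)^k\le e^t\exp(-ckt^\mu N^{-\mu}).
\]
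Choosing $t$ with $ct^\mu\ge1+A/v_2$ gives $G_N(v_2+AN^{-\mu})\le Ce^tN^\mu$ for $N\ge t$, hence (2). Finally $G_N(v_2-AN^{-\mu})\le v_2N^\mu/A$ for $N$ large, hence (3). \qed

\subsection{Estimating the third moment}\label{sec:third}
We prove Lemma~\ref{th:third}. In (H), at $h=0$ and $\gb=\gb_2$, the mean and the variance are constant. So \eqref{eq:t} reads $t_{k+1}=t_k^2+c_3(p)$, with
\begin{equation}\label{eq:c3}
c_3(p):=p^3(1-p)^3+3p^4(1-p)^2+3p(1-p)(1-p^2)^2 .
\end{equation}
Each of the three terms decreases on $[2/3,1]$. At $p=0.692$ they are smaller than $0.0097$, $0.0653$ and $0.1737$ respectively, and these numbers add up to $0.2487$. Since $\ga\ge0.47$ implies $p>0.692$, we have $c_3(p)<1/4$. By assumption $t_0<1/2$, so $t_k<1/2$ for every $k$.

In (R) we group the intersections of three replicas into runs, as is done for two-dimensional polymers in \cite{CSZ}. We assume $\ga\ge7/16$, that is $\mu\le1/8$. Set $v_3:=|\bbE\zeta_1^3|$. By \eqref{eq:chaos} and \eqref{eq:coef},
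\[
|\bbE X_N^3|\le CN^{3\ga-3}\,\Sigma,\qquad\Sigma:=\sum_{I_1,I_2,I_3}u(I_1)u(I_2)u(I_3)\,v_2^{n_2}v_3^{n_3}.
\]
The sum is over non-empty subsets of $\{1,\ldots,N\}$ such that no site belongs to exactly one of them, and $n_j$ is the number of sites that belong to exactly $j$ of them. The mean and the variance of $Y_N$ are bounded, so it suffices to prove that $\Sigma\le CN^{3-3\ga}$.

Set $\hat u(l):=\bP(l\in\sigma)$. The bounds on $u$ give $v_2\le C_0^2\mu$ and
\[
\sum_{l<n}\hat u(l)\le\frac1{\bP(\sigma_1\ge n)}\le2C_0^4\,n^\mu .
\]
Splitting dyadically, we deduce that for $j\ge1$
\begin{equation}\label{eq:dyad}
\sum_{l\ge0}\hat u(l)(j+l)^{-1/4}\le C_1\,j^{\mu-1/4}.
\end{equation}
Here and below $C_1,C_2,C_3$ depend only on $C_0$.

Read $I_1\cup I_2\cup I_3$ from left to right and cut it into {\sl runs}. A run is either one site that belongs to all three sets (a triple), or a maximal string of successive sites that belong to the same two sets only (a pair run). Summing over its interior points, a pair run of span $l\ge0$ has weight $v_2\hat u(l)$.

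After any run other than an initial pair run, two of the sets have their latest point at the end of the run. The third has its latest point at some distance $d\ge0$ before, and $d=0$ exactly after a triple. We call $d$ the state. If the next run starts $j\ge1$ sites later, there are two possibilities.
\begin{itemize}
\item It is a triple. The weight is $v_3u(j)^2u(j+d)$ and the new state is $0$.
\item It is a pair run of span $l$. If $d\ge1$ it involves the third set, by maximality. In all cases there are at most three choices of the pair, each of weight $v_2u(j)u(j+d)\hat u(l)$, and the new state is $j+l$.
\end{itemize}
Let $\mathcal T$ be the resulting kernel on the states, and let $\gp(d):=(d\vee1)^{-1/4}$. By \eqref{eq:dyad} and $\sum_{j\ge1}u(j)^2=1/v_2$,
\[
\mathcal T\gp(d)\le C_2v_2\sum_{j\ge1}j^{-\ga-1/4}(j+d)^{\ga-1}+C_0\frac{v_3}{v_2}(1+d)^{\ga-1}\le C_3\Big(v_2+\frac{v_3}{v_2}\Big)\gp(d),
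\]
where the sum is estimated by separating $j\le d$ from $j>d$. As $\ga\nearrow1/2$ with $C_0$ fixed we have $v_2\to0$, so that $\gb_2\to0$, $v_2\sim\gb_2^2$ and $v_3=O(\gb_2^3)$. We choose $\ga_0\in[7/16,1/2)$ such that $\ga>\ga_0$ implies $\gb_2<\infty$ and $\mathcal T\gp\le\gp/2$.

All the states that occur are at most $N$, and for them $1\le N^{1/4}\gp$. So the total weight of all the continuations from state $d$, including the empty one, is at most $2N^{1/4}\gp(d)$.

It remains to treat the beginning. If the first run is a triple, the contribution to $\Sigma$ is at most $CN\cdot N^{1/4}\le CN^{3-3\ga}$. If it is a pair run, its total weight is at most $3Nv_2\sum_{l<N}\hat u(l)\le CN^{2-2\ga}$. There is then a second run, which contains the first point of the remaining set, and this set contributes no factor $u$ at that point. By \eqref{eq:dyad} the second run and its continuations weigh at most
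\[
CN^{1/4}\sum_{j\le N}\big(u(j)^2+u(j)j^{\mu-1/4}\big)\le CN^{1-\ga}.
\]
Hence $\Sigma\le CN^{3-3\ga}$. \qed

\subsection{Examples of computation}\label{sec:ex}
For Gaussian disorder $\bbE\xi_1^3=(\bbE\xi_1^2)^3$. In (H), at $\gb_2$ and for $p>0.692$, this gives
\[
p^3\,\bbE\xi_1^3=\Big(\frac{1-p^2}p\Big)^3<0.43 .
\]
So for every $\ga\in[0.47,1/2)$ the model is nearly marginal, and
\[
\gb_c=\sqrt{\log\big(4^{1-\ga}-1\big)} .
\]
For any other law, $\gb_2\to0$ and $2p^3\bbE\xi_1^3\to2^{-1/2}$ as $\ga\nearrow1/2$. In (R), if $\bE z^{\tau_1}=1-(1-z)^\ga$, then $u(n)=\Gamma(n+\ga)/(\Gamma(\ga)\,n!)$, and one value of $C_0$ works for all $\ga\in[7/16,1/2)$.

We close by justifying Remark~\ref{rem:strict}, using moments of order smaller than two as in \cite{ED}. Let $\ga<1/2$ and fix $s\in(\theta,2)$. For real $a,b$ and a centered real variable $\zeta$ one has $\bbE|a+b\zeta|^s\le|a|^s+2|b|^s\bbE|\zeta|^s$. By induction, with $\epsilon:=\bbE|\zeta_1|^s$,
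\begin{equation}\label{eq:vBE}
\bbE\Big|\sum_Ic_I\zeta_I\Big|^s\le\sum_I|c_I|^s(2\epsilon)^{|I|}.
\end{equation}
In (R) we have $s(1-\ga)>1$, so $\sum_nu(n)^s<\infty$. Then \eqref{eq:coef} and \eqref{eq:vBE} show that $\|X_N\|_s$ is bounded if $\epsilon$ is small. In (H), apply \eqref{eq:vBE} to $R_{n+k}(0)$ as a function of the $R_n^{(i)}(0)$. For $\epsilon_n:=\bbE|R_n(0)-1|^s\le 1$ this gives
\[
\epsilon_{n+k}\le2(2p^s)^k\epsilon_n+C(k)\epsilon_n^2 .
\]
Since $2p^s<1$, a large fixed $k$ shows again that $\|X_N\|_s$ is bounded if $\epsilon$ is small. In both cases a small $\epsilon$ implies $\gb\le\gb_c$, by Theorem~\ref{th:main}.

Now let $\zeta_1$ be centered and two-valued, equal to $M$ with probability $2v_2/M^2$. For $M$ large, $1+\zeta_1$ is positive, so it equals $\xi_1(\gb)$ for some two-valued $\go_1$ and some $\gb$. Its variance exceeds $v_2$, while $\epsilon\to0$ as $M\to\infty$. Hence $\gb_2<\gb\le\gb_c$.

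\end{document}
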